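\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\na{\nabla}
\def\pa{\partial}
\def\Om{\Omega}
\def\La{\Lambda}
\def\ve{\varepsilon}
\def\R{{\bf R}}
\def\Sp{\mathbb S}
\def\fg{\mathfrak g}
\def\Lie{\mathcal L}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cB{\mathcal B}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Long time existence for a self-gravitating incompressible liquid near the ball in three dimensions.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the free boundary Euler equations for a homogeneous liquid body in $\R^3$ held together by its own gravity. We show that a perturbation of the static ball of size $\ve$, with vorticity of size $\ve^2$, stays regular and of size $\ve$ for a time of order $\ve^{-2}$. No symmetry is assumed. A lifespan of this order was previously known for planar bodies with zero or constant vorticity.
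\end{abstract}

\section{Introduction.}

Consider an inviscid liquid of constant density which fills a bounded region $\Om_t\subset\R^3$ at time $t$. In suitable units its velocity $v$ and pressure $p$ obey
\begin{equation}\label{euler}
(\pa_t+v\cdot\na)v=-\na p-\na\phi,\qquad \dv v=0\qquad\mbox{in }\Om_t,
\end{equation}
where the gravitational potential is
\begin{equation}\label{phi}
\phi(t,x)=-\frac3{4\pi}\int_{\Om_t}\frac{dx'}{|x-x'|}.
\end{equation}
There is no surface tension, and the surface is carried by the liquid:
\begin{equation}\label{bc}
p=0\mbox{ on }\pa\Om_t,\qquad \pa\Om_t\mbox{ has normal velocity }v\cdot N.
\end{equation}
Here $N$ is the outward unit normal. Let $B$ be the unit ball and $\Sp=\pa B$. After a dilation and a Galilean transformation we may suppose that
\begin{equation}\label{normal}
|\Om_0|=|B|,\qquad \int_{\Om_0}x\,dx=0,\qquad\int_{\Om_0}v_0\,dx=0 .
\end{equation}
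The ball at rest, with $p=\frac12(1-|x|^2)$, is a solution. We ask how long nearby solutions remain regular. The usual energy estimates reach times of order $\ve^{-1}$ for a perturbation of size $\ve$. Since the surface is compact, waves on it do not decay, and any improvement has to come from the structure of the nonlinearity.

We write $\Om_t=\{|x|<1+f(t,x/|x|)\}$, and say that a solution is of class $s$ if $f$, $v$, $\pa_tf$ and $\pa_tv$ have $s$ continuous space derivatives. Our result is the following.

\begin{theorem}\label{main}
There is $s_0$ such that for every integer $s\geq s_0$ there are an integer $s'$ and constants $\ve_0,c,C>0$ with this property. Let $0<\ve\leq\ve_0$, and let the initial data satisfy $\dv v_0=0$, \eqref{normal} and
\[
\|f_0\|_{C^{s'}(\Sp)}+\|v_0\|_{C^{s'}(\Om_0)}\leq\ve,\qquad \|\curl v_0\|_{C^{s'}(\Om_0)}\leq\ve^2 .
\]
Then \eqref{euler}--\eqref{bc} has a solution of class $s$ for $0\leq t\leq c\ve^{-2}$, and on this interval
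\[
\|f\|_{C^{s}(\Sp)}+\|v\|_{C^{s}(\Om_t)}\leq C\ve,\qquad \|\curl v\|_{C^{s}(\Om_t)}\leq C\ve^2,\qquad -\na p\cdot N\geq\tfrac12 .
\]
It is the only solution of class $s_0$ with these data.
\end{theorem}

By enlarging $\ve$ we see that all small data of size $\ve$ have a lifespan of at least
\[
\frac{c}{\ve^2+\|\curl v_0\|_{C^{s'}}}.
\]
The reciprocal of the vorticity is also the time given by the local theory for Euler's equations in a fixed ball. Our method loses derivatives, so that $s'>s$, and we do not claim that the solution breaks down after the time above.

\subsection{Background.}

Without self-gravitation, {\it a priori} estimates under the Taylor condition $-\na p\cdot N>0$ are due to Christodoulou and Lindblad \cite{CL}, and local existence to Lindblad \cite{L} and to Coutand and Shkoller \cite{CS}. Lindblad and Nordgren \cite{LN} proved short time estimates for the self-gravitating liquid, and local well-posedness is the subject of \cite{N}. The frequencies of the linear oscillations of the ball were found by Kelvin \cite{K}. For the linear stability of compressible liquid stars see \cite{Lam}.

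The closest earlier result is that of Bieri, Miao, Shahshahani and Wu \cite{BMSW}. They obtained the lifespan $\ve^{-2}$ for irrotational perturbations of the disc in two dimensions, and treated constant vorticity in \cite{BMSW2}. Their proofs rest on complex analysis. As far as we know, Theorem \ref{main} is new even when $\curl v_0=0$. For irrotational three-dimensional waves over a flat periodic surface, long time results were proved by Ionescu and Pusateri \cite{IP} and by Zheng \cite{Zh}. Ginsberg and Pusateri \cite{GP} allow vorticity below an unbounded surface, where waves disperse.

We start from the idea of \cite{LN}. One pulls the problem back to the ball by coordinates which follow the liquid and differentiates along rotations. These derivatives do not see the jump of the density, so gravity is of lower order. The surface is controlled by the Taylor term in the energy, and the interior by the transport of the curl. Lagrangian coordinates drift too far on our time scale, so we follow only the linear part of the wave motion. This makes the transport velocity quadratic, as Wu's coordinates do in \cite{W} and \cite{BMSW}. After an explicit correction, the cubic terms in the energy identity then gain half a derivative. They are therefore harmless at frequencies above $\ve^{-2}$. At lower frequencies we remove them by averaging along the linear flow. This is possible because rotation invariance excludes three-wave resonances, and it does not require us to compute these terms.

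We also use ideas from elsewhere: normal forms \cite{Sh}, in particular on spheres \cite{DS}; modified energies \cite{HITW}; the good unknown \cite{A,La}; and Nash--Moser iteration, with an approximate inverse \cite{Ze} and on long time intervals \cite{AL}. We take for granted only standard facts on Sobolev spaces, linear elliptic problems and spherical harmonics.

\section{Preliminaries.}

Points of $B$ are denoted by $y$. The letter $D$ stands for the Fr\'echet derivative, $\Lie$ for the Lie derivative, $i$ for the interior product, and $\la\,,\ra$ for the inner product of $L^2(\Sp)$. The unknown functions on $\Sp$ will have mean zero. Potentials are taken modulo constants, and operators on $\Sp$ are followed by subtraction of the mean.

Translations give rise to a zero frequency. To remove it we replace $\phi$ in \eqref{euler} by
\[
\phi_*=\phi+\tfrac45\,\bar x\cdot x,\qquad \bar x(t)=\frac1{|B|}\int_{\Om_t}x\,dx .
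\]
Since $\int_{\Om_t}\na p=\int_{\Om_t}\na\phi=0$, solutions of the new system satisfy $\bar x''=-\frac45\bar x$, and those of the old one satisfy $\bar x''=0$. Under \eqref{normal} we have $\bar x=0$ in both cases, so the two systems are equivalent.

\subsection{Change of variables.}

For a small function $\eta$ on $\Sp$ let $h$ be harmonic in $B$ with $y\cdot\na h=\eta$ on $\Sp$. Put
\[
\Phi(y)=c(\eta)\,(y+\na h(y)),\qquad c(\eta)=\Big(\frac1{|B|}\int_B\det(I+\na^2h)\Big)^{-1/3}.
\]
Then $\Om=\Phi(B)$ has the volume of $B$, and $Dc(0)=0$. Let $g$ be the pull-back by $\Phi$ of the Euclidean metric $e$, and let $J=\sqrt{\det g}$ and $\fg=Jg^{-1}$. We write $\alpha^\sharp=g^{-1}\alpha$ for a one-form $\alpha$. For a variation $\eta'$ set
\[
\zeta[\eta']=(\na\Phi)^{-1}D\Phi[\eta'],\qquad \Theta\eta'=J\,y\cdot\zeta[\eta']\big|_\Sp .
\]
Thus $\Theta\eta'$ is the normal displacement of the surface multiplied by its area element. It has mean zero, and $\Theta=I$ when $\eta=0$.

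Every domain $\{|x|<1+f\}$ of volume $|B|$, with $f$ small in $C^{n+2}$ and $n\geq4$, is of the form $\Phi(B)$ with
\begin{equation}\label{param}
\|\eta\|_{H^n}\lesssim\|f\|_{C^{n+2}} .
\end{equation}
Indeed, put $\bar\Phi=(1+\ell)(y+\na h)$ with $\ell\in\R$. The map $(f,\ell,\eta)\mapsto|\bar\Phi|-1-f(\bar\Phi/|\bar\Phi|)$ is $C^1$ with values in $H^n(\Sp)$, and its derivative in $(\ell,\eta)$ at the origin is $\ell+\eta$. The implicit function theorem gives a unique small zero, and the volume condition forces $1+\ell=c(\eta)$.

\subsection{Hodge-decomposition.}

A one-form on $B$ splits as $\alpha=dQ_g\alpha+P_g\alpha$, where $\fg P_g\alpha$ is divergence-free and tangent to $\Sp$. We write $P=P_e$ and $Q=Q_e$. If $\alpha=P\alpha$, the usual divergence-curl estimate reads
\begin{equation}\label{divcurl}
\|\alpha\|_{H^{j}(B)}\approx\|d\alpha\|_{H^{j-1}(B)},\qquad j\geq1 .
\end{equation}
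For $w$ on $\Sp$ let $w^g$ be its $g$-harmonic extension, and let $Gw=y\cdot\fg\,dw^g|_\Sp$. The operator $G$ is symmetric and positive.

A {\it state} is a triple $(\eta,\psi,r)$, where $\psi$ is a function on $\Sp$ and $r=Pr$. It determines
\[
\theta=d(\psi+Q_gr|_\Sp)^g+P_gr,\qquad \omega=d\theta=dr .
\]
The form $\theta$ is the only one with $\dv(\fg\theta)=0$, $Q\theta|_\Sp=\psi$ and $P\theta=r$. We regard it as the pull-back of $v_jdx^j$, so that $\omega$ is the vorticity. Set
\[
b=\theta^\sharp-\zeta\big[\Theta^{-1}G(\psi+Q_gr)\big],\qquad D_t=\pa_t+\Lie_b .
\]
The field $b$ is tangent to $\Sp$. The equations of motion are equivalent to
\begin{equation}\label{system}
\begin{aligned}
\pa_t\eta&=\Theta^{-1}G(\psi+Q_gr),\\
\pa_t\psi&=\big(-b\cdot\na\psi-Q\Lie_br+\tfrac12|\theta|_g^2-\phi_*\circ\Phi\big)\big|_\Sp,\\
\pa_tr&=-P\Lie_br .
\end{aligned}
\end{equation}
To see this, note that the first equation is the kinematic condition in \eqref{bc}. When it holds, $D_t$ is the pull-back of $\pa_t+\Lie_v$. Euler's equation with $p=0$ on the surface then says that $D_t\theta$ is exact, with a potential which equals $\frac12|\theta|_g^2-\phi_*\circ\Phi$ on $\Sp$. Since $D_t\theta=dD_tQ\theta+\pa_tr+\Lie_br$, this is the content of the other two equations.

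Regard the values of $G$ as densities on $\Sp$. Then each operator $T(g)$ among $G$, $G^{-1}$, $Q_g$ and $w\mapsto w^g$ is covariant under diffeomorphisms of $\overline B$. Applying this to the flow of $b$ gives
\begin{equation}\label{natural}
[\Lie_b,T(g)]=DT(g)[\Lie_bg],\qquad [D_t,T(g)]=DT(g)[D_tg].
\end{equation}

\subsection{Norms.}\label{norms}

Let $0<\delta\leq1$. We work on the interval $[0,\delta^{-2}]$ with the unknown
\[
u=(u_1,u_2,u_3)=(\eta/\delta,\ \psi/\delta,\ r/\delta^2),
\]
and write \eqref{system} as $\pa_tu=F(u)$. At the end $\delta$ will be a large multiple of $\ve$. For a single function $\|\cdot\|_s$ is the $H^s$ norm, and
\[
\|u\|_s=\|u_1\|_{H^s(\Sp)}+\|u_2\|_{H^{s+1/2}(\Sp)}+\|u_3\|_{H^s(B)} .
\]
For pairs $(u_1,u_2)$ the last term is omitted. Given an integer $k\geq0$ and a number $\mu\geq1$, let
\[
\|\cdot\|_{s,k}=\sum_{j=0}^k\mu^{-j}\|\cdot\|_{s+j}.
\]
{\it Constants may depend on $s$ and $k$, but never on $\delta$ or $\mu$.} By the Leibniz rule, $\|f_1f_2\|_{s,k}\lesssim\|f_1\|_{|s|+3,k}\|f_2\|_{s,k}$, and $\|\cdot\|_{s,k}$ is an algebra norm when $s\geq2$.

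We call a function of $u$ {\it regular} if for each $s\geq0$ there is $d$, independent of $k$, such that the function is holomorphic and bounded in $\|\cdot\|_{s,k}$ on a complex ball $\|u\|_{d,k}<\kappa_{s,k}$. We use the same word for linear operators depending on $u$. If their mapping properties are not specified, we mean the operator norm from $\|\cdot\|_{d,k}$ to $\|\cdot\|_{s,k}$. Compositions of regular maps are regular, and so are derivatives, by Cauchy's estimate. We write $O(\delta^j)$ for $\delta^j$ times a regular map. If $T$ is a regular function of the unscaled state, then Taylor's formula gives
\begin{equation}\label{taylor}
T=T_0+\delta T_1[u]+O(\delta^2),
\end{equation}
where $T_1$ is linear and depends only on $(u_1,u_2)$.

Estimates in these norms are tame. If $\|u\|_d\leq\kappa$, choose
\begin{equation}\label{mu}
\mu^k=1+\|u\|_{d+k}/\kappa .
\end{equation}
Then $\|u\|_{d,k}\lesssim\kappa$ by interpolation. For small $\kappa$ a regular operator therefore satisfies $\|T(u)z\|_{s+k}\lesssim\|z\|_{d+k}+\|u\|_{d+k}\|z\|_d$.

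\subsection{Special derivatives.}

Let $Z_1,Z_2,Z_3$ be the rotation fields, and let $Z^I$ denote a product of $|I|$ of them. On $\Sp$ put
\[
\La=\big(\tfrac14-\textstyle\sum Z_j^2\big)^{1/2},\qquad m=(1+\La/\mu)^k .
\]
On spherical harmonics of degree $l$ we have $\La=l+\frac12$, and $\|mw\|_s\approx\|w\|_{s,k}$.

We say that an operator $T(u)$ on $\Sp$ has {\it order $q$} if the following two conditions hold. First, $(u,w)\mapsto T(u)w$ commutes with rotations. Second, for each real $s$ the map $T$ is holomorphic and bounded from some ball $\|u\|_d<\kappa$ to the operators from $H^{s+q}$ to $H^s$. The next lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{comm}
If $T$ has order $q$, then so does $[\La,T]$. Moreover, for each real $s$ there is $d$, independent of $k$, such that
\[
T^\flat=mTm^{-1}-T
\]
is holomorphic and bounded from a ball $\|u\|_{d,k}<\kappa$ to the operators from $H^{s+q-1}$ to $H^s$.
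\end{lemma}

\subsection{Kelvin's frequencies.}

At the ball, $G$ equals $G_0=l$ on harmonics of degree $l$. We have $\na\phi=y$ on $\Sp$, and the operator with kernel $(4\pi|y-y'|)^{-1}$ equals $(2l+1)^{-1}$. Hence the linearization of $F$ at zero is
\[
Lu=(G_0u_2,\,-A_0u_1,\,0),\qquad A_0=\begin{cases}\frac45,&l=1,\\[2pt]1-\frac3{2l+1},&l\geq2.\end{cases}
\]
The group $e^{tL}$ is uniformly bounded in all our norms. On the first two components its frequencies are $\pm\lambda_l$, where
\[
\lambda_l^2=\frac{2l(l-1)}{2l+1}\quad(l\geq2),\qquad \lambda_1=\lambda_2 .
\]
The following consequence is proved in Appendix \ref{appB}.

\begin{lemma}\label{nf}
Let $\cB$ be a bounded, rotation invariant trilinear form on pairs $(u_1,u_2)$. There is a form $\widehat\cB$ such that
\[
\widehat\cB(Lu,u',u'')+\widehat\cB(u,Lu',u'')+\widehat\cB(u,u',Lu'')=\cB(u,u',u'') .
\]
Likewise, if $F_2$ is a bounded bilinear map from pairs to pairs which commutes with rotations, there is $\widehat F_2$ such that
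\[
\widehat F_2(Lu,u')+\widehat F_2(u,Lu')-L\widehat F_2(u,u')=F_2(u,u').
\]
Every bound for $\cB$ or $F_2$ in the norms $\|\cdot\|_{s,k}$ holds, up to a constant, for $\widehat\cB$ or $\widehat F_2$.
\end{lemma}

\section{Elliptic estimates.}

In this section we check that the coefficients of \eqref{system} and of its linearization are regular.

\subsection{Estimates for $v$.}

\begin{lemma}\label{ellv}
Let $s\geq0$. For $\|g-e\|_{s+3,k}$ small, the operators below depend holomorphically on $g$, and
\begin{gather*}
\|dw^g\|_{s,k}+\|Gw\|_{s-1/2,k}\lesssim\|w\|_{s+1/2,k},\\
\|G^{-1}\sigma\|_{s+1/2,k}\lesssim\|\sigma\|_{s-1/2,k},\qquad\|dQ_g\alpha\|_{s,k}\lesssim\|\alpha\|_{s,k}.
\end{gather*}
The maps $\Phi,g,\Theta^{\pm1},\zeta,\theta$ and $b$ are regular, and $G$ has order $1$.
\end{lemma}

\begin{proof}
With $\Delta_D$ the Dirichlet Laplacian of $B$, we have
\begin{align*}
dw^g&=dw^e-d\Delta_D^{-1}\dv\big((\fg-I)dw^g\big),\\
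dQ_g\alpha&=dQ\big(\fg\alpha-(\fg-I)dQ_g\alpha\big).
\end{align*}
The operators $d\Delta_D^{-1}\dv$ and $dQ$ are bounded on every $H^s(B)$ with $s\geq0$, and hence for $\|\cdot\|_{s,k}$. By the product estimate both equations are solved by Neumann series. The bound for $G$ is the normal trace estimate for divergence-free fields. On $\Sp$ we have $\na h=\eta y+\na_\Sp G_0^{-1}\eta$, so $\Theta$ loses no derivatives. The inverses of $G$ and $\Theta$ are again given by Neumann series. Finally, the bounds for $G$ at lower Sobolev indices follow from its symmetry by duality.
\end{proof}

\subsection{Estimates for $\phi$.}

Define the single layer potential
\[
\mathcal S\sigma(y)=\frac3{4\pi}\int_\Sp\frac{\sigma(y')\,dS(y')}{|\Phi(y)-\Phi(y')|},\qquad y\in\Sp .
\]

\begin{lemma}\label{ellphi}
The function $\phi_*\circ\Phi$ is regular, and $\mathcal S$ has order $-1$.
\end{lemma}

\begin{proof}
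As in \cite[Section 3.1]{LN}, we extend the coordinates and use tangential derivatives. Extend $\Phi-y$ to $\R^3$ by a linear extension operator, with support in $|y|<2$. Then $\chi=\phi\circ\Phi$ satisfies
\begin{equation}\label{trans}
\na\chi=\na\Delta^{-1}(3J1_B)-\na\Delta^{-1}\dv\big((\fg-I)\na\chi\big).
\end{equation}
Measure functions by the sum of their $H^s$ norms in $B$ and in $1<|y|<3$. We claim that $\na\Delta^{-1}$ and $\na\Delta^{-1}\dv$ are bounded in this norm on data supported in $|y|\leq2$. For $s=0$ this is the $L^2$ estimate. The $Z_j$ commute with both operators and annihilate $1_B$, so tangential derivatives obey the same estimate. On either side of $\Sp$, the radial derivative of a vector field is determined by its divergence, its curl and its tangential derivatives. Together with interior regularity this proves the claim for integer $s$ by induction, and for all $s\geq0$ by interpolation.

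Thus \eqref{trans} is solved by a Neumann series. The additional term in $\phi_*$ is a polynomial in $\Phi$ and $\na\Phi$. For $\mathcal S$ we replace the source $3J1_B$ by $-3\sigma\,dS=3\dv(1_B\na(G_0^{-1}\sigma)^e)$. This gives the bound from $H^{s-1/2}$ to $H^{s+1/2}$ for $s\geq0$, and symmetry gives the other indices.
\end{proof}

\subsection{Estimates for $p$.}

For any state, let $p$ solve $-\Delta p=\pa_iv^j\pa_jv^i+3$ in $\Om$ with $p=0$ on $\pa\Om$. Taking the divergence of \eqref{euler} shows that this is the pressure at any time at which \eqref{system} holds. The Neumann series for the Dirichlet problem shows that $p\circ\Phi$ is regular. Let $a$ be $(-\na p\cdot N)\circ\Phi$ divided by the area element of $\Phi|_\Sp$, and set
\[
A\sigma=a\sigma-\mathcal S\sigma+\frac3{5\pi}\,\Phi\cdot\int_\Sp\sigma\,\Phi\,dS .
\]
Then $a=1+O(\delta)$. The operator $A$ is symmetric, has order $0$, and equals $A_0$ at $u=0$.

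\begin{proposition}\label{expand}
We have $b=O(\delta^2)$, $\omega=O(\delta^2)$ and
\[
F(u)=Lu+\delta F_2(u,u)+O(\delta^2),
\]
where $F_2$ is a symmetric bilinear map from pairs to pairs which commutes with rotations.
\end{proposition}

\begin{proof}
The linear part of $\theta^\sharp$ is $\na\psi^e+r$, and that of $\zeta[\Theta^{-1}G(\psi+Q_gr)]$ is $\na\psi^e$. So the linear part of $b$ is $r=\delta^2u_3$. This is the reason for our choice of $\Phi$. Since $Qr=0$, all terms containing $r$ in the first two lines of \eqref{system} are $O(\delta^3)$. The third line is $O(\delta^4)$. It remains to apply Taylor's formula and to divide the three lines by $\delta$, $\delta$ and $\delta^2$.
\end{proof}

\section{The linearized equations.}

Let $(\eta',\psi',r')$ be a variation of a smooth state, and let $\zeta=\zeta[\eta']$. The variation $v'$ of the velocity at a fixed point $x$ pulls back to $\vartheta=\theta'-\Lie_\zeta\theta$. We use the unknowns $\sigma=\Theta\eta'$, $w=Q_g\vartheta|_\Sp$ and $\rho=P\vartheta$. Explicitly,
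\begin{equation}\label{good}
\sigma=\Theta\eta',\qquad \rho=r'-Pi_\zeta\omega,\qquad w=\psi'+(Q_g\rho-Q\Lie_\zeta\theta)|_\Sp .
\end{equation}
Since $\dv v'=0$, we have $\vartheta=dw^g+P_g\rho$.

From now on we scale $(\sigma,w,\rho)$ in the same way as $u$, keep the same letters, and write $W=(\sigma,w,\rho)=\cG(u)z$, where $z$ is the variation of $u$. The triangular form of \eqref{good} shows that $\cG^{\pm1}=I+O(\delta)$. Define the operator $\cM(u)$ by declaring that $\pa_tW=\cM(u)W+H$ means
\begin{equation}\label{model}
\begin{aligned}
D_t\sigma&=Gw+H_1,\\
D_tw&=-A\sigma+\big(\delta\dot Q\rho-Q_gi_{\vartheta^\sharp}\omega\big)\big|_\Sp+H_2,\\
PD_t\rho&=-\delta^{-1}Pi_{\vartheta^\sharp}\omega+H_3,
\end{aligned}
\end{equation}
where now $\vartheta=dw^g+\delta P_g\rho$. Here $\sigma$ is a density, so that $\Lie_b\sigma=\dv_\Sp(\sigma b)$. The operator $\dot Q$ is $DQ_g[D_tg]$, with $\pa_t\eta$ replaced by its value from \eqref{system}. Thus $\dot Q=O(\delta)$ and $\cM=L+O(\delta)$.

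\begin{lemma}\label{lin}
For arbitrary smooth $u(t)$ and $z(t)$, with $u$ small,
\[
(\pa_t-\cM(u))\,\cG(u)z=\cG(u)\big(\pa_tz-DF(u)z\big)+D\cG(u)[\pa_tu-F(u)]z .
\]
\end{lemma}

\begin{proof}
By the chain rule this is equivalent to the identity
\begin{equation}\label{ident}
D\cG(u)[F(u)]z+\cG(u)DF(u)z=\cM(u)\cG(u)z
\end{equation}
for fixed $u$ and $z$. Consider the family $u+\tau z+tF(u+\tau z)$. Its velocity is always divergence-free, and at $t=0$ it satisfies the equations of motion for all small $\tau$. We differentiate these equations in $\tau$ at $t=\tau=0$, in the coordinates $x$.

Let $\nu$ be the variation of $1_{\Om_t}$, which is the push-forward of the unscaled $\sigma\,dS$. From $\pa_t1_{\Om_t}+\dv(v1_{\Om_t})=0$ we get $\pa_t\nu+\dv(v\nu)=v'\cdot N\,dS$. Its pull-back is $D_t\sigma=Gw$. The variation of Euler's equation is $\pa_tv'+v\cdot\na v'+v'\cdot\na v=-\na(p'+\phi_*')$. Before scaling, its pull-back is
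\begin{equation}\label{lineuler}
D_t\vartheta+i_{\vartheta^\sharp}\omega=-d\big((p'+\phi_*')\circ\Phi\big).
\end{equation}
On the surface, $p'$ is $-\na p\cdot N$ times the normal displacement. Hence $(p'+\phi'_*)\circ\Phi=A\sigma$ on $\Sp$.

Applying $P$ to \eqref{lineuler} gives the third line of \eqref{model} with $H=0$. Applying $Q_g$ and using \eqref{natural} gives the second. Here $\dot Q\vartheta=\dot QP\vartheta$, because $Q_g\,d\chi=\chi$ for every metric $g$. Thus $\pa_tW=\cM W$ at $t=0$, which is \eqref{ident}.
\end{proof}

\section{Energy estimates.}

The main step of the proof is the following bound. The function $u$ in it need not solve the equations of motion.

\begin{theorem}\label{energy}
There is $d$ such that for every $k$ the following holds when $\kappa$ is small enough. Let $u$ be smooth in space and $C^1$ in time, with
\begin{equation}\label{hyp}
\|u\|_{d,k}+\delta^{-1}\|\pa_tu-Lu\|_{d,k}\leq\kappa\qquad\mbox{on }[0,\delta^{-2}].
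\end{equation}
Then for $W(0)$ and $H$ smooth in space, \eqref{model} has a unique smooth solution, and
\[
\|W(t)\|_{0,k}\lesssim\|W(0)\|_{0,k}+\int_0^t\|H\|_{0,k}\,d\tau,\qquad0\leq t\leq\delta^{-2}.
\]
\end{theorem}

We first prove the estimate. Put $\mathcal N=\|W\|_{0,k}$, and call a term {\it negligible} if it is bounded by a constant times $\delta^2\mathcal N^2+\mathcal N\|H\|_{0,k}$. We will construct an energy $E_1+E_2+E_3+E_4\approx\mathcal N^2$ whose derivative is negligible. Only finitely many Sobolev indices $s$ occur, and they do not depend on $k$. This determines $d$.

Let $\widetilde W=(\tilde\sigma,\tilde w)=(m\sigma,mw)$. By Lemma \ref{ellv}, the terms containing $\dot Q$ and $\omega$ in the second line of \eqref{model} are bounded in $\|\cdot\|_{1/2,k}$ by $C\delta^2\mathcal N$. We apply Lemma \ref{comm} to $G$, $A$ and $\delta^{-2}b\cdot\na$, and obtain
\begin{equation}\label{wave}
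\begin{aligned}
(\pa_t+b\cdot\na)\tilde\sigma&=(G+G^\flat)\tilde w+R_1,\\
(\pa_t+b\cdot\na)\tilde w&=-(A+A^\flat)\tilde\sigma+R_2,
\end{aligned}
\end{equation}
where $\|(R_1,R_2)\|_0\lesssim\delta^2\mathcal N+\|H\|_{0,k}$. The operators $G^\flat$ and $A^\flat$ vanish at $u=0$.

We call a rotation invariant trilinear form on pairs {\it good} if
\begin{equation}\label{goodform}
|\cB(u,\widetilde W,\widetilde W')|+|\cB(u,\widetilde W',\widetilde W)|\lesssim\|u\|_{d,k}\|\widetilde W\|_{-1/2}\|\widetilde W'\|_0 .
\end{equation}
For example, if $T$ is linear in $(u_1,u_2)$, then $\la T\tilde w,\tilde\sigma'\ra$ and $\la T\tilde w,\tilde w'\ra$ are good when $T$ has order $0$, and $\la T\tilde\sigma,\tilde\sigma'\ra$ is good when $T$ has order $-1$. The sign $\simeq$ will denote equality up to negligible terms and terms $\delta\cB(u,\widetilde W,\widetilde W)$ with $\cB$ good.

\subsection{$E_1$.}

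The kinetic energy of the wave and the Taylor term give
\[
E_1=\la G\tilde w,\tilde w\ra+\la A\tilde\sigma,\tilde\sigma\ra\approx\|\widetilde W\|_0^2 .
\]
In the notation of \eqref{taylor}, let $G'=G_1[Lu]$ and $A'=A_1[Lu]$. By \eqref{hyp}, $\pa_tG$ and $\pa_tA$ differ from $\delta G'$ and $\delta A'$ by operators of the same orders and of size $\delta^2$.

The transport terms contribute negligibly, both here and in $E_2$. Indeed, $b\cdot\na$ is skew-symmetric up to multiplication by $\dv_\Sp b=O(\delta^2)$. Moreover, if $T$ is one of $G,G',A,A',A_0,\La^{\pm1}$, then $[b\cdot\na,T]$ has the mapping properties of $T$ and has size $\delta^2$. For $G$ and for $\La=G_0+\frac12$ this follows from \eqref{natural} and Lemma \ref{ellv}. For $G'$ it follows by differentiating \eqref{natural} in $g$. The operators $A$, $A'$ and $A_0$ are multiplications up to terms of order $-1$, so for them it is clear.

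The leading terms of \eqref{wave} cancel in $\pa_tE_1$, since $G$ and $A$ are symmetric. The terms $2\la A\tilde\sigma,G^\flat\tilde w\ra-2\la G\tilde w,A^\flat\tilde\sigma\ra$ are $\simeq0$, by Lemma \ref{comm} and \eqref{taylor}. Thus
\begin{equation}\label{dE1}
\pa_tE_1\simeq\delta\la G'\tilde w,\tilde w\ra+\delta\la A'\tilde\sigma,\tilde\sigma\ra .
\end{equation}

\subsection{$E_2$.}

The terms in \eqref{dE1} are not good, and we cancel them explicitly. Let $K=AG$ and $K_0=A_0G_0$, and define operators of order $0$ by
\[
U=-\tfrac12\La^{-1}(K-K_0),\qquad V=\tfrac12(A'-G'\La^{-1}).
\]
Set
\[
E_2=\la U\tilde w,G\tilde w\ra+\la UA\tilde\sigma,\tilde\sigma\ra+\delta\la V\tilde\sigma,\tilde w\ra .
\]
Then $|E_2|\lesssim\kappa\delta\mathcal N^2$. Because of the factor $\delta$, the contributions to $\pa_tE_2$ of $G^\flat$, $A^\flat$, $R_1$ and $R_2$ are negligible. So are the terms in which $\pa_t$ falls on the displayed factors $G$ and $A$. Also $\delta\la(\pa_tV)\tilde\sigma,\tilde w\ra\simeq0$.

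The leading terms of \eqref{wave}, inserted in the first two terms of $E_2$, give
\[
-\la UA\tilde\sigma,G\tilde w\ra-\la U\tilde w,GA\tilde\sigma\ra+\la UAG\tilde w,\tilde\sigma\ra+\la UA\tilde\sigma,G\tilde w\ra=\la[U,K]\tilde w,\tilde\sigma\ra .
\]
Now
\[
2[U,K]=\La^{-1}[\La,K]\La^{-1}K+[\La^{-1}K_0-I,K],
\]
and $\La^{-1}K_0-I$ has order $-1$. By Lemma \ref{comm}, $[U,K]$ has order $0$. It vanishes at $u=0$, so this contribution is $\simeq0$.

Up to a term of size $\delta^2$ we have $\pa_tU=\delta U'$, where $U'=-\frac12\La^{-1}(A'G_0+A_0G')$. Collecting what is left,
\begin{align*}
\pa_t(E_1+E_2)\simeq{}&\delta\la(G'+G_0U'+VG_0)\tilde w,\tilde w\ra\\
&+\delta\la(A'+U'A_0-A_0V)\tilde\sigma,\tilde\sigma\ra .
\end{align*}
We may replace $G_0$ by $\La$ and $A_0$ by $I$, since the errors are good. The first operator then becomes
\[
G'-\tfrac12(A'\La+G')+\tfrac12(A'\La-G')=0 .
\]
The second becomes $\frac12\La^{-1}[\La,A']+\frac12\La^{-1}[\La,G']\La^{-1}$, which has order $-1$ by Lemma \ref{comm}. We conclude that there is a good form $\cB$ such that
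\begin{equation}\label{dE2}
\pa_t(E_1+E_2)=\delta\cB(u,\widetilde W,\widetilde W)+\mbox{negligible terms}.
\end{equation}

\subsection{$E_3$.}

Let $\Pi$ be the spectral projection onto $\La\leq\delta^{-2}$. With $\widehat\cB$ from Lemma \ref{nf}, set
\[
E_3=-\delta\widehat\cB(u,\Pi\widetilde W,\Pi\widetilde W).
\]
Again $|E_3|\lesssim\kappa\delta\mathcal N^2$. The cut-off is placed so that both of the following hold:
\begin{gather}
\|(I-\Pi)\widetilde W\|_{-1/2}\lesssim\delta\mathcal N,\label{high}\\
\|\Pi(b\cdot\na\widetilde W)\|_{-1/2}\lesssim\delta^{-1}\|b\cdot\na\widetilde W\|_{-1}\lesssim\delta\mathcal N .\label{low}
\end{gather}
We also have $\|(G-G_0)\tilde w\|_{H^{-1/2}}+\|(A-A_0)\tilde\sigma\|_{L^2}\lesssim\delta\mathcal N$. So \eqref{wave} and \eqref{low} give
\[
\|(\pa_t-L)\Pi\widetilde W\|_{-1/2}\lesssim\delta\mathcal N+\|H\|_{0,k}.
\]
The form $\widehat\cB$ obeys \eqref{goodform}. Using \eqref{hyp} as well, we may therefore replace each time derivative in $\pa_tE_3$ by $L$, with a negligible error. By Lemma \ref{nf} the result is $-\delta\cB(u,\Pi\widetilde W,\Pi\widetilde W)$. By \eqref{goodform} and \eqref{high}, removing the projections costs another negligible term. Together with \eqref{dE2}, this shows that $\pa_t(E_1+E_2+E_3)$ is negligible.

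\subsection{$E_4$.}

The right side of the equation for $\rho$ has size $\delta$, which is too large. Its main part describes the displacement of the vorticity by the wave, and is a time derivative. Let
\[
\xi=\big(d(G^{-1}\sigma)^g\big)^\sharp,\qquad\rho_*=\rho+\delta^{-1}Pi_\xi\omega .
\]
Then $\|\rho_*-\rho\|_{0,k}\lesssim\kappa\delta\mathcal N$. By \eqref{hyp}, $D_tg$ has size $\delta$ and $D_t\omega$ has size $\delta^3$. From \eqref{natural}, Lemma \ref{ellv} and the first line of \eqref{model},
\[
\|D_t\xi-\vartheta^\sharp\|_{0,k}\lesssim\delta\mathcal N+\|H\|_{0,k}.
\]
Since $D_t$ preserves exact forms, $PD_tP=PD_t$. Therefore
\[
PD_t\rho_*=\delta^{-1}P\big(i_{D_t\xi-\vartheta^\sharp}\,\omega+i_\xi D_t\omega\big)+H_3=:R_3,
\]
and $\|R_3\|_{0,k}\lesssim\delta^2\mathcal N+\|H\|_{0,k}$. In particular $D_t\,d\rho_*=dR_3$. Put
\[
E_4=\|\rho_*\|_{L^2}^2+\sum_{j=1}^k\mu^{-2j}\|d\rho_*\|_{H^{j-1}}^2 .
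\]
By \eqref{divcurl}, $E_4\approx\|\rho_*\|_{0,k}^2$. We pair the equation for $\rho_*$ with $\rho_*=P\rho_*$, and the derivatives of the equation for $d\rho_*$ with the corresponding derivatives of $d\rho_*$. No boundary terms arise, because $b$ is tangent to $\Sp$. The commutators are controlled by $|\na^jb|\lesssim\delta^2\mu^{j-1}$ for $1\leq j\leq k+1$. Hence $\pa_tE_4$ is negligible.

For small $\kappa$ the sum $E=E_1+\dots+E_4$ is comparable to $\mathcal N^2$, and we have shown that $\pa_tE\lesssim\delta^2E+E^{1/2}\|H\|_{0,k}$. Gronwall's inequality gives the estimate in Theorem \ref{energy}, and with it uniqueness.

\subsection{Solvability.}

Here constants may depend on $u$ and $\delta$. The coefficients are smooth in space, by elliptic regularity and, in the case of $\Theta^{-1}$, by commutation with the $Z_j$. Take $(\sigma,w,d\rho)$ as unknowns and pull back by the flow of $b$. Then $D_t$ becomes $\pa_t$. The system takes the form $\pa_t\sigma=Gw$, $\pa_tw=-A\sigma$, $\pa_td\rho=0$, apart from the source and from terms which are bounded on $H^n\times H^{n+1/2}\times H^{n-1}$ for every $n\geq1$. The transformed $G$ and $A$ are symmetric, positive and $C^1$ in time, and commutation with the $Z_j$ preserves their mapping properties.

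Project the first two equations onto harmonics of degree at most $l$. This gives a linear ordinary differential equation in a Banach space. The projection commutes with the $Z_j$, so the leading terms cancel in the derivative of
\[
\sum_{|I|\leq n}\big(\la GZ^Iw,Z^Iw\ra+\la AZ^I\sigma,Z^I\sigma\ra\big)+\|d\rho\|_{H^{n-1}}^2 .
\]
This quantity is therefore bounded independently of $l$, for each $n$. A weak limit is the required solution, and Theorem \ref{energy} is proved.

\section{Proof of Theorem \ref{main}.}

For functions on $[0,\delta^{-2}]$ define
\begin{align*}
[H]_k&=\delta^{-1}\sup_t\|H\|_k+\delta^{-1}\sup_{|t-t'|\leq1/\delta}\Big\|\int_{t'}^te^{-\tau L}H(\tau)\,d\tau\Big\|_k,\\
|u|_k&=\sup_t\|u\|_k+[(\pa_t-L)u]_k .
\end{align*}
The first norm admits all terms of size $\delta^2$, and those terms of size $\delta$ which oscillate relative to the linear flow. For a source $H$ together with an initial value $z_0$ we put $[(H,z_0)]_k=[H]_k+\|z_0\|_k$. Given the datum $u^{\rm in}$, we look for a zero of
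\[
\cE(u)=\big(\pa_tu-F(u),\ u(0)-u^{\rm in}\big).
\]

\subsection{An approximate inverse.}

\begin{proposition}\label{tame}
For every sufficiently large integer $d$ there is $\kappa>0$ such that the following holds. Let $\|u^{\rm in}\|_{24d}\leq1$, and let $u$ be smooth in space with $|u|_d\leq\kappa$. Then there is a linear operator $\Psi(u)$ such that, for $0\leq k\leq23d$,
\begin{gather}
[\cE(u)]_k\lesssim1+|u|_{k+d},\quad[D\cE(u)z]_0\lesssim|z|_d,\quad[D^2\cE(u)(z,z)]_0\lesssim|z|_d^2,\label{t1}\\
|\Psi(u)Y|_k\lesssim[Y]_{k+d}+|u|_{k+d}[Y]_d,\label{t2}\\
[D\cE(u)\Psi(u)Y-Y]_0\lesssim[\cE(u)]_d\,[Y]_d .\label{t3}
\end{gather}
\end{proposition}

\begin{proof}
Each step below is tame, by the choice \eqref{mu}, with a loss of derivatives independent of $k$. In Theorem \ref{energy} we make this choice with $|u|_{d+k}$ in place of $\|u\|_{d+k}$. A finite composition of tame estimates is tame, so it is enough to keep track of the powers of $\delta$.

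We use Proposition \ref{expand}. The term $O(\delta^2)$ and its derivatives are bounded in $[\,\cdot\,]$. For the quadratic term, Lemma \ref{nf} gives
\[
F_2(u,z)=(\pa_t-L)\widehat F_2(u,z)-\widehat F_2\big((\pa_t-L)u,z\big)-\widehat F_2\big(u,(\pa_t-L)z\big).
\]
Multiply by $e^{-tL}$ and integrate over an interval of length at most $1/\delta$. It follows that $[\delta F_2(u,z)]$ is bounded in terms of the suprema of the norms of
\begin{equation}\label{weak}
u,\qquad z,\qquad\delta^{-1}(\pa_t-L)u,\qquad\delta^{-1}(\pa_t-L)z .
\end{equation}
This proves \eqref{t1}.

For smooth $Y=(H,z_0)$ let $W$ solve $\pa_tW=\cM W+\cG H$ with $W(0)=\cG z_0$, and put $z=\Psi(u)Y=\cG^{-1}W$. Divide $[0,\delta^{-2}]$ into intervals with lengths between $1/(2\delta)$ and $1/\delta$. Define $\bar H$ by letting $e^{-tL}\bar H$ be the mean of $e^{-tL}H$ on each of them, and set
\[
W_*(t)=\int_0^te^{(t-\tau)L}(H-\bar H)\,d\tau .
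\]
This function vanishes at the points of the partition. Hence $\|W_*\|_k\lesssim\delta[H]_k$, while $\|\bar H\|_k\lesssim\delta^2[H]_k$. The difference $W-W_*$ solves \eqref{model} with the source
\[
\bar H+(\cG-I)H+(\cM-L)W_*,
\]
which has size $\delta^2$. Theorem \ref{energy} now bounds $\sup_t\|z\|_k$ by the right side of \eqref{t2}.

By Lemma \ref{lin},
\begin{equation}\label{zeq}
\pa_tz-DF(u)z=H-\cG^{-1}D\cG(u)[\pa_tu-F(u)]z .
\end{equation}
Since $D\cG=O(\delta)$ and $\|\pa_tu-F(u)\|_k\leq\delta[\cE(u)]_k$, the last term carries a factor $\delta^2$. This gives \eqref{t3}. Equation \eqref{zeq} also bounds $\delta^{-1}\sup_t\|(\pa_t-L)z\|_k$. We then control the quantities \eqref{weak}, and hence $[(DF(u)-L)z]_k$. A second use of \eqref{zeq} bounds $[(\pa_t-L)z]_k$, which completes \eqref{t2}. The operator $\Psi(u)$ extends by continuity to $Y$ of finite regularity.
\end{proof}

\subsection{Existence.}

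Fix $d\geq s$ as in Proposition \ref{tame}. For $\beta\geq1$ let $S_\beta$ be the projection onto $\La\leq\beta$ on the first two components. On the third component, $S_\beta$ consists of extension to $\R^3$, a smooth Fourier cut-off at frequency $\beta$, restriction to $B$, and $P$. These operators commute with $\pa_t$ and $L$. So for $j\leq k$,
\[
|S_\beta z|_k\lesssim\beta^{k-j}|z|_j,\qquad|z-S_\beta z|_j\lesssim\beta^{j-k}|z|_k,
\]
and the same holds for $[\,\cdot\,]$. Let $\beta_0$ be large and $\beta_{n+1}=\beta_n^{3/2}$. Define
\[
u^0=0,\qquad z^n=-\Psi(u^n)\cE(u^n),\qquad u^{n+1}=u^n+S_{\beta_n}z^n .
\]
Suppose that $\|u^{\rm in}\|_{24d}\leq\beta_0^{-8d}$. We claim that for all $n$
\begin{equation}\label{induct}
|u^n|_{7d}\leq\kappa,\qquad[\cE(u^n)]_d\leq\beta_n^{-8d},\qquad1+|u^n|_{24d}\leq\beta_n^{6d}.
\end{equation}
This is true for $n=0$. Assume it up to $n$, and write $\beta=\beta_n$. By \eqref{t1} and \eqref{t2},
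\[
|z^n|_0\lesssim\beta^{-8d},\qquad|z^n|_{22d}\lesssim\beta^{6d}.
\]
Hence $|u^{n+1}-u^n|_{7d}\lesssim\beta^{-d}$ and $1+|u^{n+1}|_{24d}\lesssim\beta^{8d}$. For large $\beta_0$ this gives the first and third inequalities at step $n+1$. Taylor's formula, \eqref{t1} and \eqref{t3} give
\[
[\cE(u^{n+1})]_0\lesssim[\cE(u^n)]_d^2+|z^n-S_\beta z^n|_d+|S_\beta z^n|_d^2\lesssim\beta^{-14d}.
\]
Also $[\cE(u^{n+1})]_{23d}\lesssim\beta^{9d}$. Splitting with $S_\beta$, we find
\[
[\cE(u^{n+1})]_d\lesssim\beta^d\beta^{-14d}+\beta^{-22d}\beta^{9d}\lesssim\beta^{-13d}.
\]
Since $\beta_{n+1}^{-8d}=\beta^{-12d}$, the claim follows. The choice of $\beta_0$ does not depend on $\delta$. Thus $u^n$ converges to a function $u$ with $|u|_{7d}\leq\kappa$ and $\cE(u)=0$.

Now take data as in Theorem \ref{main}, with $s'=24d+10$. By \eqref{param} and \eqref{divcurl} they define a state with
\[
\|u^{\rm in}\|_{24d}\lesssim\ve/\delta+\ve^2/\delta^2 .
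\]
Choose $\delta=C_1\ve$, with $C_1$ so large that $\|u^{\rm in}\|_{24d}\leq\beta_0^{-8d}$, and require $\ve_0\leq1/C_1$. We obtain a solution of \eqref{system}, and hence of \eqref{euler}--\eqref{bc}, for $t\leq(C_1\ve)^{-2}$. The bounds in the theorem follow from Sobolev's inequality, because $\Phi-y$, $\theta$ and $a-1$ are $O(\delta)$, and $\omega$ is $O(\delta^2)$.

\subsection{Uniqueness.}

Suppose that a second solution of class $s_0$ agrees with ours up to time $t_0$. For a short time after $t_0$ it is described, through \eqref{param}, by a solution $u+z$ of \eqref{system} with $z$ small and $z(t_0)=0$. By Lemma \ref{lin}, $\cG(u)z$ solves \eqref{model} with the source $\cG(u)\big(F(u+z)-F(u)-DF(u)z\big)$. We use the estimate of Theorem \ref{energy} with $\mu=1$ and a fixed $k$ which covers the loss in $\cG^{-1}$. Its proof involves only finitely many derivatives, so it applies when $s_0$ is large. For some fixed $d_0$ we get
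\[
\|z(t)\|_0\lesssim\int_{t_0}^t\|z\|_{d_0}^2\,d\tau\lesssim\int_{t_0}^t\|z\|_{2d_0}\|z\|_0\,d\tau .
\]
Gronwall's inequality gives $z=0$. The two solutions therefore agree as long as both are defined, and Theorem \ref{main} is proved.

\appendix

\section{Properties of $\La$.}\label{appA}

\begin{proof}[Proof of Lemma \ref{comm}]
Since $T$ commutes with rotations,
\begin{equation}\label{equiv}
[Z_j,T(u)]=DT(u)[\Lie_{Z_j}u].
\end{equation}
So $[Z_j,T]$ has the mapping properties of $T$, at the cost of one derivative of $u$. Consequently
\[
T''=[\La^2,T]=-\sum_j\big(Z_j[Z_j,T]+[Z_j,T]Z_j\big)
\]
has order $q+1$. The operator $T'=[\La,T]$ satisfies $\La T'+T'\La=T''$. For finite sums $w,w'$ of spherical harmonics it follows that
\[
\la T'w,w'\ra=\int_0^\infty\la T''e^{-\tau\La}w,e^{-\tau\La}w'\ra\,d\tau .
\]
We use $T'':H^{s+q+1/2}\to H^{s-1/2}$ and $\int_0^\infty\|e^{-\tau\La}w\|_{s+1/2}^2\,d\tau\approx\|w\|_s^2$. The Cauchy--Schwarz inequality gives $|\la T'w,w'\ra|\lesssim\|w\|_{s+q}\|w'\|_{-s}$, so $T'$ has order $q$.

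Now iterate \eqref{equiv} for $T'$. An $n$-fold commutator of $T'$ with rotation fields is a sum of derivatives of $T'$, applied to Lie derivatives of $u$ of total order $n$. If $n\leq k$ and $\|u\|_{d,k}$ is small, Cauchy's estimate bounds its norm from $H^{s+q}$ to $H^s$ by $C\mu^n$. Since
\[
\|(1+\La/\mu)^jw\|_s\approx\sum_{|I|\leq j}\mu^{-|I|}\|Z^Iw\|_s,
\]
the operators $(1+\La/\mu)^jT'(1+\La/\mu)^{-j}$ with $j\leq k$ are uniformly bounded from $H^{s+q}$ to $H^s$. The lemma follows from the identity
\[
T^\flat=\sum_{j=0}^{k-1}(1+\La/\mu)^j\,T'\,(1+\La/\mu)^{-j}(\mu+\La)^{-1}.\qedhere
\]
\end{proof}

\section{Three-wave interactions.}\label{appB}

\begin{lemma}\label{gap}
If $j,l,n\geq1$ and $n\leq j+l$, then $\lambda_j+\lambda_l-\lambda_n\geq\frac1{40}$.
\end{lemma}

\begin{proof}
For $l\geq2$ we have $\lambda_l^2=l-\frac32+\frac3{4l+2}$. The sequence $\lambda_l$ is nondecreasing and $\lambda_1=\lambda_2$, so we may assume that $2\leq j\leq l$ and $n=j+l$. Since $\lambda_j\lambda_l\geq\frac45$,
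\[
(\lambda_j+\lambda_l)^2-\lambda_n^2\geq2\lambda_j\lambda_l-\tfrac32\geq\tfrac18\lambda_j\lambda_l .
\]
In particular $\lambda_j+\lambda_l+\lambda_n\leq4\lambda_l$. Dividing, we get $\lambda_j+\lambda_l-\lambda_n\geq\lambda_2/32>\frac1{40}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nf}]
Multiply $1/(i\lambda)$ by a smooth even function which vanishes near $0$ and equals $1$ for $|\lambda|\geq\frac1{40}$. The product lies in $H^1(\R)$. Hence there is a real $\gamma\in L^1(\R)$ with
\[
\int\gamma(\tau)e^{i\tau\lambda}\,d\tau=\frac1{i\lambda}\qquad\mbox{for }|\lambda|\geq\tfrac1{40}.
\]
Define
\begin{align*}
\widehat\cB(u,u',u'')&=\int\gamma(\tau)\,\cB(e^{\tau L}u,e^{\tau L}u',e^{\tau L}u'')\,d\tau,\\
\widehat F_2(u,u')&=\int\gamma(\tau)\,e^{-\tau L}F_2(e^{\tau L}u,e^{\tau L}u')\,d\tau .
\end{align*}
The bounds are inherited because $e^{\tau L}$ is uniformly bounded.

It suffices to check the identities on eigenvectors of $L$ made of spherical harmonics. By the Clebsch--Gordan rule, a rotation invariant trilinear form on harmonics of degrees $j,l,n$ vanishes unless each degree is at most the sum of the other two. The same rule applies to the components of $F_2$. For such degrees, every combination $\lambda=\pm\lambda_j\pm\lambda_l\pm\lambda_n$ satisfies $|\lambda|\geq\frac1{40}$, by Lemma \ref{gap}. The integrals above thus divide each component by $i\lambda$, and the left sides of the two identities multiply it by $i\lambda$.
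\end{proof}

\end{document}
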